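\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ve}{\mathbf{e}}
\DeclareMathOperator{\var}{Var}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1: }}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title[Fluctuations in Euclidean FPP]{Nonrandom fluctuations and power-law variance growth in Euclidean first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_n$ be the passage time from $0$ to $n\ve_1$ in the Euclidean first-passage percolation model of Howard and Newman, and let $\mu$ be the time constant. Damron and Wang bounded $\E T_n-\mu n$ by an assumed scale of concentration times an iterated logarithm, and asked whether $\E T_n-\mu n\le C\sqrt{\var T_n}$. We prove this inequality and the matching lower bound in every dimension $d\ge2$, with no unverified hypothesis. The main step is to show that the variance grows at least like a positive power of $n$ in every dimension. We also prove concentration on the scale of the standard deviation, and a bound on geodesic wandering with no logarithmic factor.
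\end{abstract}
\maketitle

\section{Introduction}

Euclidean first-passage percolation (FPP), due to Howard and Newman \cite{HN97}, is built from a Poisson process $Q$ of unit intensity in $\bR^d$, $d\ge 2$, and an exponent $\alpha>1$. A path is a finite sequence $(q_1,\dots,q_k)$ in $Q$, and its passage time is $\sum_i|q_{i+1}-q_i|^\alpha$. For $x,y\in\bR^d$, let $T(x,y)$ be the least passage time of a path joining the points of $Q$ nearest to $x$ and to $y$, and let $M(x,y)$ be the minimizing path. Put
\[
T_n=T(0,n\ve_1),\qquad \mu=\lim_{n\to\infty}\frac{\E T_n}{n},\qquad \sigma_n=\sqrt{\var T_n}.
\]
One has $0<\mu<\infty$ \cite[Theorem 1]{HN97}, and subadditivity gives $\E T_n\ge\mu n$.

The error $T_n-\mu n$ has a random part $T_n-\E T_n$ and a nonrandom part $\E T_n-\mu n$. Damron and Wang \cite{DW} asked whether the first controls the second, in the sense that
\[
\E T_n-\mu n\le C\sigma_n .
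\]
We show that it does, for all $d\ge2$ and $\alpha>1$, and that the two sides have the same order.

Earlier arguments for removing logarithms need a fluctuation scale that grows like a power of $n$. For $d\ge3$ such growth was not known for $\sigma_n$; to our knowledge it was not even known that $\sigma_n\to\infty$. Most of this paper is a proof that $\sigma_n\ge cn^\theta$ for some $\theta>0$. In particular, this model has no upper critical dimension above which the fluctuation exponent vanishes.

\subsection{Background}

We recall two results. Only the first is used in our proofs.

\begin{thm}[{\cite[Theorem 2.1]{HN01}}]\label{thm:HN}
Let $\kappa_1=\min\{1,d/\alpha\}$ and $\kappa_2=1/(4\alpha+3)$. For $0\le t\le cn^{\kappa_2}$,
\[
\pr(|T_n-\E T_n|>t\sqrt n)\le C\exp(-ct^{\kappa_1}).
\]
\end{thm}

\begin{thm}[{\cite[Theorem 2.5]{DW}}]\label{thm:DW}
Suppose the inequality above holds, for some $\kappa_1,\kappa_2>0$, with $\sqrt n$ replaced by an eventually increasing function $\psi(n)$. Suppose also that $t^{\kappa_3-1}\le\psi(n/t)/\psi(n)\le Ct^{-\kappa_3}$ for some $\kappa_3\in(0,1/2)$, all large $n$ and $1\le t\le\sqrt n$. Then for each $k$ and all large $n$,
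\[
\E T_n\le\mu n+C_k\psi(n)(\log^{(k)}n)^{1/\kappa_1},
\]
where $\log^{(k)}$ is the $k$-fold iterated logarithm.
\end{thm}

Alexander \cite{A20} removed the iterated logarithm for FPP on certain isotropic random graphs, assuming exponential concentration on a scale that grows like a power. The work closest to ours is that of Basu, Sidoravicius and Sly \cite{BSS}. It states the analogues of Theorems \ref{thm:mean}, \ref{thm:conc} and \ref{thm:wander} below for $d=2$, under axioms whose verification for the present model is deferred to a companion paper. Their argument needs a polynomial lower bound on the variance, which comes from planarity, and they note that no such bound is known for $d\ge3$. (Gaps in \cite{BSS} are reported in \cite{AB}. We use none of its results.)

In general dimension, Bernstein, Damron and Greenwood \cite[Theorem 1.1]{BDG} proved $\sigma_n^2\le Cn/\log n$, and Nakajima \cite{N} proved $\E T_n-\mu n\ge c\log\log n$. For Riemannian models with bounded densities, upper bounds of order $n^{1/2-\varepsilon}$ on the fluctuations appear in \cite{BSS2} for $d=2$ and in \cite{AB} for all $d$.

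Here is the idea behind the growth of $\sigma_n$. Call $\mu|y-x|$ minus the time needed to go from $x$ to $y$ a \emph{gain}. Suppose the scale $s$ of the gains barely changes between lengths $m$ and $e^{HK}m$, where $H$ is large and $K$ is much larger. A union bound shows that the cumulative gain along a geodesic never rises by more than $C_HKs$. A function with this property can look as if it has a step of height $Ks$, at a positive fraction of the scales, only at a fraction $e^{-cHK}$ of the locations. But we can insert such a step at any prescribed location, without moving the rest of the geodesic, at a cost $e^{-CK}$ in probability, where $C$ does not depend on $H$. For large $H$ this is a contradiction.

Several ingredients have precedents. Sums over skeletons with the BK inequality are used in \cite{A97}, chaining over scales in \cite{DW,A20,AB}, and record scales in \cite{BSS}. Resampling arguments go back to \cite{BK}. Proposition \ref{prop:extra} is a Poisson substitute for the Gaussian convexity inequalities of \cite{PV,Chen}. The argument about steps was suggested by lower bounds for differentially private counting, and Lemma \ref{lem:tree} is close in spirit to the tree arguments of \cite{BDL,HL}. The lower bound on $\E T_n-\mu n$ adapts an argument of \cite{ADH}.

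\medskip
\textbf{Notation:} we write $x=(x_1,x_\perp)\in\bR\times\bR^{d-1}$, and $|\cdot|$ is the Euclidean norm. Lengths such as $n,m,r$ are real numbers. Constants $c,C>0$ may change from line to line and depend only on $d$ and $\alpha$ unless we say otherwise. The letter $K$ is a parameter that is always taken sufficiently large.

\section{Main results}

Fix $d\ge2$ and $\alpha>1$.

\begin{thm}\label{thm:mean}
For all large $n$,
\[
c\,\sigma_n\le\E T_n-\mu n\le C\sigma_n .
\]
\end{thm}

\begin{thm}\label{thm:growth}
There is $\theta>0$ such that $\sigma_n\ge c(n/m)^\theta\sigma_m$ for all large $m$ and all $n\ge m$. In particular, $\var T_n\ge cn^{2\theta}$ for large $n$.
\end{thm}

\begin{thm}\label{thm:conc}
For all large $n$ and all $t\ge0$,
\[
\pr(|T_n-\mu n|\ge t\sigma_n)\le Ce^{-t^c}\qquad\text{and}\qquad\pr(T_n\le\mu n-c\sigma_n)\ge c .
\]
\end{thm}

\begin{thm}\label{thm:wander}
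For all large $n$ and all $t\ge0$, the probability that $M(0,n\ve_1)$ has a point at distance more than $t\sqrt{n\sigma_n}$ from the segment $[0,n\ve_1]$ is at most $Ce^{-t^c}$.
\end{thm}

Theorem \ref{thm:mean}, the second part of Theorem \ref{thm:conc} and the variance bound of \cite{BDG} give the following improvement of Theorem \ref{thm:DW}.

\begin{cor}
If $\psi$ is any positive function such that $(T_n-\E T_n)/\psi(n)$ is tight as $n\to\infty$, then $\E T_n-\mu n=O(\psi(n))$. Also, $\E T_n-\mu n=O(\sqrt{n/\log n})$.
\end{cor}

We work with a scale $b(n)$, defined in \eqref{eq:b}, on which gains have exponential tails by definition. The proof has three steps.
\begin{itemize}
\item \textbf{Step 1 (Upper tail):} a bound $b(r)\le Br^{1/K}$ also controls slow passage times.
\item \textbf{Step 2 (Growth):} a record value of $b(r)r^{-1/K}$ at $m$ is beaten before $e^{HK}m$.
\item \textbf{Step 3 (Induction):} hence $b$ grows like a power on all scales, and $b(n)$, $\sigma_n$ and $\E T_n-\mu n$ are comparable.
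\end{itemize}

\textbf{Organization of the paper:} Section \ref{sec:prelim} contains the basic estimates. The three steps are carried out in Sections \ref{sec:upper}, \ref{sec:growth} and \ref{sec:induction}.

\section{Preliminary Results}\label{sec:prelim}

We use two inequalities for Poisson processes. By the FKG inequality \cite[Theorem 20.4]{LP}, increasing functions of $Q$ are positively correlated. By the BK inequality \cite{vdB}, the probability that finitely many increasing events are guaranteed by pairwise disjoint finite subsets of $Q$ is at most the product of their probabilities. (This passes from bounded regions to $\bR^d$ by monotone convergence.)

\subsection{A monotone passage time}

As in \cite{HN01}, for $h\ge1$ let $\varphi_h(t)$ equal $t^\alpha$ on $[0,h]$, continued by its tangent line. Let $\varphi=\varphi_{h_0}$, where $h_0$ is a large constant fixed in Lemma \ref{lem:glue}, and let $\kappa=\alpha h_0^{\alpha-1}\ge2\mu$. Then $\kappa(t-h_0)\le\varphi(t)\le\min\{\kappa t,t^\alpha\}$.

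A \emph{route} from $x$ to $y$ is a polygonal curve from $x$ to $y$ through a possibly empty sequence of distinct points of $Q$, its \emph{vertices}. Its first and last edges cost $\varphi(|e|)$, and every other edge $e$ costs $|e|^\alpha$. Erasing a loop lowers the cost, so we may allow repeated vertices when constructing routes. Let $\tau(x,y)$ be the infimum of the costs. It is decreasing in $Q$, is $\kappa$-Lipschitz in $x$ and in $y$, and is at most $\kappa|x-y|$.

Spreading the cost of each edge uniformly along it defines a \emph{clock} on a route. If we cut a route at finitely many points, the pieces are routes with disjoint vertex sets, since a cut point counts as an endpoint. By convexity, each piece costs at most the clock time it takes.

\begin{lem}\label{lem:glue}
Let $\Sigma$ be $\bR^d$ or a slab of width at least one. There are decreasing functions $\zeta_\Sigma(y)\ge0$ of $Q\cap\Sigma$, for $y\in\overline\Sigma$, with
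\[
\pr\Big(\sup_{|y-y_0|\le1}\zeta_\Sigma(y)>t\Big)\le Ce^{-t^c}\qquad\text{for all }y_0,
\]
such that for $x,y\in\overline\Sigma$ the points of $Q\cap\Sigma$ nearest to $x$ and to $y$ are joined by a path in $Q\cap\Sigma$ of passage time at most $\varphi(|x-y|)+\zeta_\Sigma(y)/2$. With $\zeta=\zeta_{\bR^d}$,
\begin{equation}\label{eq:glue}
\tau(x,z)\le\tau(x,y)+\tau(y,z)+\zeta(y),\qquad|T(x,y)-\tau(x,y)|\le\zeta(x)+\zeta(y).
\end{equation}
\end{lem}

\begin{pf}
Let $\varrho(z)$ be the distance from $z$ to $Q\cap\Sigma$. Let $\Gamma(y,x)$ be the sum of $(2\varrho(z)+2)^\alpha$ over the points $z\in[y,x]$ at integer distance from $y$. The Poisson points nearest to these $z$ and to $x$ form a path of passage time at most $\Gamma(y,x)$. Set
\[
\zeta_\Sigma(y)=\kappa h_0+2\sup_x\,[\Gamma(y,x)-\varphi(|x-y|)].
\]
Replacing end edges by such paths gives the first inequality in \eqref{eq:glue} and the upper bound on $T-\tau$. (If a route has no vertex, use the Lipschitz property for the former.) Also $\tau(x,y)\le T(x,y)+\varrho(x)^\alpha+\varrho(y)^\alpha$.

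Suppose $\Gamma(y,x)$ has $k$ terms, and let $L=(k+t)^{\varepsilon}$ with $\varepsilon$ small. We have $\pr(\varrho(z)>L)\le Ce^{-cL}$. After truncating $\varrho$ at $L$, the terms split into $O(L)$ families of independent variables of size $O(L^\alpha)$ and bounded mean. Hoeffding's inequality gives $\pr(\Gamma(y,x)>Ck+t)\le Ce^{-(k+t)^c}$. As $\varrho$ is $1$-Lipschitz, moving $x$ and $y$ a bounded distance changes $\Gamma$ by a bounded factor. A union bound over a net shows that, with probability at least $1-Ce^{-t^c}$, we have $\Gamma(y,x)\le C'|x-y|+t$ for all $x$ and all $|y-y_0|\le1$. Choose $h_0$ so that $\kappa\ge C'$.
\end{pf}

Theorem \ref{thm:HN}, \eqref{eq:glue} and a union bound give
\begin{equation}\label{eq:linear}
\pr\Big(\min_{|x|=r}\tau(0,x)\le\mu r/2\Big)\le Ce^{-r^c}.
\end{equation}
So optimal routes exist, and there are finitely many between two given points. \emph{The geodesic} will mean the optimal route whose vertex sequence is lexicographically first.

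The \emph{gain} of a route from $x$ to $y$ is $\mu|y-x|$ minus its cost. Let
\[
G_r=\mu r-\tau(0,r\ve_1)\in[-\kappa r,\mu r].
\]
Then $G_r/r\to0$ in probability and in mean. Requiring a closely spaced chain of Poisson points along the axis shows that $\pr(G_r\ge\mu r/2)\ge e^{-Cr}$ for $r\ge1$. So we can fix $b_0\in(0,1]$ with $\E e^{G_r/b_0}\to\infty$. Put $A_0=e/\E e^{-\zeta(0)/b_0}$ and
\begin{equation}\label{eq:b}
b(n)=\min\{s\ge b_0:\ \E e^{G_r/s}\le A_0\text{ for all }r\le n\}.
\end{equation}
By Jensen's inequality the condition holds for every $s\ge b(n)$. The function $b$ is nondecreasing, is $o(n)$, and exceeds $b_0$ for large $n$. It is continuous because $G_r$ is Lipschitz in $r$. If $b(n)>b_0$, then $b(n)\le\mu n$ and
\begin{equation}\label{eq:attain}
\E e^{G_r/b(n)}=A_0\quad\text{and}\quad b(r)=b(n)\qquad\text{for some }r\le n .
\end{equation}

\subsection{Meshes}

For $a\ge s\ge b_0$, call $(a,s)$ a \emph{mesh} if, with probability at least $1/2$,
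\begin{equation}\label{eq:mesh}
\tau(0,x)+\zeta(x)\le\mu x_1+Ks\quad\text{for all }x\in[a,2a]\times[-\sqrt{as},\sqrt{as}]^{d-1}.
\end{equation}
As $K$ is large, $(s,s)$ is a mesh for every $s\ge b_0$. The \emph{cells} of a mesh are the translates of $\cC=[0,a]\times[0,\sqrt{as}]^{d-1}$ by $z\in a\bZ\times\sqrt{as}\,\bZ^{d-1}$, and sums over $z$ range over this lattice. Define $\hat z=z+3a\ve_1$, $D(x)=\mu(|x|-x_1)$, and
\[
V_\eta(z)=\max\{(\mu-\eta)(y_1-x_1)-\tau(x,y):x\in\cC,\ y\in z+\cC\},\qquad V=V_0 .
\]
Use \eqref{eq:mesh} to connect $-a\ve_1$ to $\cC$, and $z+\cC$ to $z+2a\ve_1$. All events involved are increasing, so FKG and \eqref{eq:glue} give
\begin{equation}\label{eq:cell}
\pr(V(z)\ge t)\le4\,\pr(G_{|\hat z|}\ge t+D(\hat z)-2Ks).
\end{equation}
Consequently
\begin{equation}\label{eq:cellmgf}
\E e^{V(z)/S}\le4A_0e^{2K}e^{-D(\hat z)/S}\qquad\text{if }S\ge\max\{s,b(|\hat z|)\}.
\end{equation}
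Since $D(x)\ge\mu|x_\perp|^2/(2|x|)$, we also have
\begin{equation}\label{eq:sum}
\sum_{|\hat z|\le r}e^{-D(\hat z)/S}\le C\Big(\frac{rS}{as}\Big)^d\qquad\text{if }r\ge a,\ S\ge s.
\end{equation}

Let $\omega(x)=c_0|x_\perp|^2/(a+|x|)$, with $c_0$ so small that $\omega(y-x)\le D(\hat z)/2+Cs$ for $x\in\cC$ and $y\in z+\cC$. Set
\[
\Theta(x,y)=\mu|y_1-x_1|+\omega(y-x)-\tau(x,y).
\]
For $r\ge Ca$ and $S\ge\max\{s,b(2r)\}$, \eqref{eq:cellmgf}, \eqref{eq:sum} and reflection symmetry give
\begin{equation}\label{eq:theta}
\E\exp\Big(\frac1S\max_{x\in\cC,\ |y-x|\le r}\Theta(x,y)\Big)\le Ce^{2K}\Big(\frac{rS}{as}\Big)^d .
\end{equation}

\begin{lem}\label{lem:straight}
Let $(a,s)$ be a mesh, $n\ge Ca$, and $\max\{s,b(10n)\}\le S\le W\le Y\le cn$. Outside an event of probability at most $Ce^{2K}(nY/as)^{2d}e^{-W/S}$, every route from $0$ to $n\ve_1$ of cost at most $\mu n+Y$ has the following properties. Its edges have length and cost at most $CY$, and whenever $x$ precedes $y$ on it,
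\begin{equation}\label{eq:straight}
\Theta(x,y)\le W,\qquad x_1-y_1\le C_1Y,\qquad|(y-x)_\perp|\le C_1\sqrt{Y(a+Y+|y_1-x_1|)}.
\end{equation}
\end{lem}

\begin{pf}
The set $\mathcal Z=\{|x|\le2n,\ |x_\perp|\le C\sqrt{nY}\}$ meets $O((nY/as)^d)$ cells. By \eqref{eq:theta}, outside an event of the stated probability, $\Theta(x,y)\le W$ for all $x\in\mathcal Z$ and $|y|\le2n$. A point $y$ of the route with $|y|\le2n$ then satisfies
\[
\mu(|y_1|+|n-y_1|)+\omega(y)\le\mu n+3Y,
\]
so $y\in\mathcal Z$ and $|y|<2n$. By continuity the whole route lies in $\mathcal Z$. Cutting at $x$ and $y$ gives $\mu(x_1-y_1)_++\omega(y-x)\le4Y$, which implies \eqref{eq:straight}. Cutting at the ends of an edge $e$ shows that its cost is at most $\mu|e|+3Y$, while this cost is at least $2\mu|e|-C$.
\end{pf}

\subsection{Sums over skeletons}

\begin{lem}\label{lem:chain}
Fix a mesh $(a,s)$, numbers $S,\rho>0$ and $\eta\ge0$, and $g\in(0,\infty]$. Put
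\begin{gather*}
Z=e^{g/S}\sum_{|z|\le\rho+da}\pr(V_\eta(z)\ge g)+5\sum_{||z|-\rho|\le da}\E e^{\min\{V_\eta(z),g\}/S},\\
Z_0=5\sum_{|z|\le\rho+da}\E e^{V_\eta(z)/S},
\end{gather*}
omitting the first term of $Z$ if $g=\infty$. If $Z\le1/2$, then $\E e^{(G_N-\eta N)/S}\le4Z_0\,2^{-N/\rho}$ for all $N>0$.
\end{lem}

\begin{pf}
Give a piece from $x$ to $y$ of the geodesic from $0$ to $N\ve_1$ the score $(\mu-\eta)(y_1-x_1)$ minus its clock time. Starting at $0$, cut whenever the score of the current piece reaches $g$ or its displacement reaches $\rho$. This yields $j\ge N/\rho-1$ complete pieces and a final piece, and their scores add up to $G_N-\eta N$.

Label each piece by the offset $z$ between the cells of its endpoints and by a number $v$. Here $v=g$ for a piece stopped at score $g$; otherwise $v$ is the score rounded down to $S\bZ$. By BK, a given sequence of labels has probability at most $\prod\pr(V_\eta(z)\ge v)$. For any random variable $X$ we have $\sum_{k\in\bZ}e^{k+1}\pr(X\ge k)\le5\E e^X$. Summing over the labels therefore bounds the expectation by $Z_0\sum_{j\ge N/\rho-1}Z^j$.
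\end{pf}

\begin{lem}\label{lem:zero}
Let $(a,s)$ be a mesh and $A\ge1$. If $(2d+8)a\le r\le e^{AK}a$ and $b(r)\le2s$, then
\[
\pr(G_r\ge-CAKs)\ge e^{-CAK}.
\]
\end{lem}

\begin{pf}
Apply Lemma \ref{lem:chain} with $S=4s$, $\eta=0$, $g=\infty$ and $\rho=r-(d+4)a$. Since $\E G_N=o(N)$, Jensen's inequality forces $Z>1/2$. For each $z$ in the sum, $r-|\hat z|$ is a sum of boundedly many lengths in $[a,2a]$. So \eqref{eq:mesh} and FKG give $\E e^{G_{|\hat z|}/S}\le e^{CK}\E e^{G_r/S}$. By \eqref{eq:cell} and \eqref{eq:sum}, $\E e^{G_r/S}\ge e^{-CAK}$. As $\E e^{2G_r/S}\le A_0$, the Paley--Zygmund inequality finishes the proof.
\end{pf}

\section{The Upper Tail Step}\label{sec:upper}

The scale $b$ controls only fast passage times. In this section we prove two propositions that extend this control to slow ones.

\begin{prop}\label{prop:extra}
There is $\delta>0$ with the following property. Suppose that $s\ge b(r)$, $s\ge C\log^{1/\delta}(2+r)$ and $1\le k\le s^\delta$. If $\pr(G_r\ge-ks)\ge e^{-k}$, then $\pr(G_r\le-Cks)\le2e^{-k}$.
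\end{prop}

\begin{prop}\label{prop:upper}
There are constants $J,A_1,p\ge1$ such that the following holds for large $K$. Let $\psi(r)=Br^{1/K}$ with $B\ge K^p$, and suppose $b\le\psi$ on $[1,n]$. Then for $r\in[1,n]$:
\begin{enumerate}
\item[(a)] $(\max\{\psi(r),e^{-JK}r\},\psi(r))$ is a mesh;
\item[(b)] $\pr(G_r\le-A_1K\psi(r)u^p)\le e^{-uK}$ for all $u\ge1$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:extra}}

We may assume $s\le r$, since $G_r\ge-\kappa r$. Let $\ell=\lceil s^\delta\rceil$, with $\delta$ so small that $\ell^{\alpha+d+2}\le\sqrt s$. Since $\log r\le s^\delta$ and $s$ is large, every error of the form $Cr^d\ell^Ce^{-c\ell^d}$ below is at most $e^{-3s^\delta}$.

\medskip\noindent\textbf{Truncation.}
Take a cube of side $O(r)$ that contains the ball of radius $2\kappa r/\mu$ about $0$ and is tiled by \emph{blocks} of side $\ell$ with integer corners. Define $f$ like $G_r$, but using only Poisson points in this cube, and charging $\varphi_\ell(|e|)$ instead of $|e|^\alpha$.

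Let $\mathcal N$ be the increasing event that each point of the cube is within $\varepsilon\ell$ of a Poisson point in the cube, where $2(\frac12+\varepsilon)^\alpha<1$. Then $\pr(\mathcal N^c)\le Cr^de^{-c\ell^d}$. On $\mathcal N$, an edge between vertices that is longer than $\ell$ is improved by inserting a vertex near the point at distance $\ell/2$ along it. So $f\le G_r$ on $\mathcal N$. Also $f\ge G_r$ if the geodesic stays in the cube. By \eqref{eq:linear} and FKG, if $\delta$ is small,
\begin{equation}\label{eq:trunc}
\pr(f\ne G_r)\le e^{-2s^\delta},\qquad\E e^{f/s}\le\E[e^{f/s}\mid\mathcal N]\le2A_0 .
\end{equation}
Changing the points in one block changes $f$ by at most $C\ell^\alpha$. Indeed, one can replace the part of a route between its first and last vertices in the block, together with the two adjacent edges, by a single edge.

Put $\beta=1/s$ and $\phi(\lambda)=\lambda^{-1}\log\E e^{\lambda f}$, a smooth nondecreasing function on $\bR$. We will prove that, for some $c_1>0$,
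\begin{equation}\label{eq:ode}
\beta\phi'(\lambda)\le C\,(\phi(\beta)-\phi(\lambda)+1)\qquad\text{for }0<|\lambda|\le c_1\beta .
\end{equation}
This suffices. By \eqref{eq:trunc} and the hypothesis, $\phi(\beta)\le Cs$ and $\phi(c_1\beta)\ge-Cks$. Gronwall's inequality then gives $\phi(-c_1\beta)\ge-Cks$, and Markov's inequality and \eqref{eq:trunc} give the proposition.

Fix $0<|\lambda|\le\beta/32$, and let $\nu$ have density proportional to $e^{\lambda f}$. Its relative entropy with respect to $\pr$ is $I=\lambda^2\phi'(\lambda)$, and $\E_\nu f=\phi(\lambda)+I/\lambda$. Reveal the blocks in turn. In each block, first reveal the number of points, and then, one at a time, the real coordinates $X_j\in[0,\ell]$ of the randomly labeled points. Let $\rho_j$ be the conditional density of $X_j$ under $\nu$, given the past, relative to the uniform law. Write $\langle\cdot\rangle$ for the average over $[0,\ell]$, and set
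\[
v=\lambda^{-2}\,\E_\nu\sum_j\langle(\rho_j-1)^2\rangle .
\]
By the bound on block changes, every conditional density under $\nu$ of variables from boundedly many blocks is within $C|\lambda|\ell^\alpha$ of $1$.

\medskip\noindent\textbf{The coordinates carry a fixed share of the entropy.}
We claim that
\begin{equation}\label{eq:share}
\phi'(\lambda)\le Cv+1 .
\end{equation}
Divide a block into unit cubes. The \emph{core} of the unit cube with center $z$ is the ball $\{|x-z|\le1/8\}$. Call the cube \emph{caged} if $\{1/8<|x-z|<1/4\}$ contains no Poisson point, and every point of the sphere $\{|x-z|=1/4\}$ is within $\varepsilon'$ of a Poisson point.

For small $\varepsilon'$, no optimal route has a vertex in a caged core. To see this, redirect the edge into its first such vertex, and the edge out of its last, to Poisson points near where these edges cross the sphere. Each edge is shortened by at least $1/16$, which saves at least $16^{-\alpha}$. The two new vertices can be joined along the sphere at cost $C(\varepsilon')^{\alpha-1}$.

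Fix the earlier blocks. Let $F$ be the conditional density under $\nu$ of the whole current block, and $N$ its number of points. In this paragraph, moments refer to the Poisson law on the block. List the unit cubes with the caged ones first, and empty the cores of the first $\lceil c\ell^d\rceil$. Let $F^\circ$ and $N^\circ$ be the resulting values of $F$ and $N$. Cubes are caged independently with positive probability, so for small $c$ we have $F^\circ=F$ outside an event of probability $e^{-c'\ell^d}$. The list depends only on points outside the cores. Hence $N-N^\circ$ is Poisson, with mean of order $\ell^d$, and is independent of the remaining configuration. By generating functions, $N^\circ$ is Poisson too. Conditioning on $N$ maps the $i$-th orthonormal Charlier polynomial of $N^\circ$ to $(\E N^\circ/\E N)^{i/2}$ times that of $N$. Since $\E[F^\circ\mid N]=\E[\E[F^\circ\mid N^\circ]\mid N]$, it follows that $\var\E[F^\circ\mid N]\le(1-c)\var F^\circ$. Therefore
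\[
\E[F\log F]\le\var F\le C\,\E\var(F\mid N)+C\lambda^2\ell^{2\alpha}e^{-c\ell^d}.
\]
Expand $\E\var(F\mid N)$ in martingale differences along the coordinates. As $F\le2$, it is at most $2\E[F\sum_j\langle(\rho_j-1)^2\rangle]$, where the sum is over the coordinates in the block. Summing over blocks with the chain rule for entropy proves \eqref{eq:share}.

\medskip\noindent\textbf{Moving the points.}
Let $X$ have law $\nu$. Put
\[
u_j(x)=-\int_0^x(\rho_j-1),\qquad t=\frac{\beta}{32\lambda},\qquad X_j'=X_j+tu_j(X_j),
\]
and leave the numbers of points unchanged. We have $|t|\ge1$, $u_j(0)=u_j(\ell)=0$ and $|tu_j'|\le1/2$. So $X\mapsto X'$ is a triangular bijection, and the conditional density of $X_j'$ at the image of $x$ is $\rho_j(x)/(1+tu_j'(x))$. Its $\chi^2$-divergence from the uniform law is at most $8t^2\langle(\rho_j-1)^2\rangle$. Thus the relative entropy $I'$ of the law of $X'$ satisfies
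\begin{equation}\label{eq:ent}
I'\le I+\beta^2v/128 .
\end{equation}

We bound $f(X')$ from below by moving the vertices of a route that is optimal for $X$. The cost of this route is a $C^1$ function of the coordinates, and its gradient at $X$ is almost surely $-\nabla f(X)$. We have $\rho_j'=\lambda\rho_j\E_\nu[\partial_jf\mid\text{past},X_j]$. Integrating by parts, the expected first-order term is
\[
t\,\E_\nu\sum_j u_j(X_j)\,\partial_jf=\frac t\lambda\,\E_\nu\sum_j\langle u_j\rho_j'\rangle=\frac{\beta v}{32}.
\]

Let $\gamma=(2-\alpha)_+<1$. If an edge $e$ changes by a vector $w$, its cost exceeds the linear approximation by at most $C(\ell^\alpha+|e|^{-\gamma})|w|^2$. For $\alpha\ge2$ this is a bound on the Hessian, and for $\alpha<2$ it follows from the concavity of $x\mapsto\varphi_h(\sqrt x)$. The total remainder is thus at most
\[
Ct^2\sum_j\|u_j\|_\infty^2(\ell^\alpha+\xi_j^{-\gamma}),
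\]
where $\xi_j$ is the distance from the point with coordinate $X_j$ to the nearest other Poisson point or endpoint. The function $u_j$ is determined by the past, and $\|u_j\|_\infty^2\le\ell^2\langle(\rho_j-1)^2\rangle$. Because $\gamma<1$, integrating over $X_j$ alone replaces $\xi_j^{-\gamma}$ by at most $C(1+N_j)$, where $N_j$ counts the points in the block of $X_j$ and its neighbors. The terms with $N_j\le2(3\ell)^d$ contribute at most $Ct^2\lambda^2\ell^{\alpha+d+2}v$ in expectation. By Poisson tail bounds, the others contribute at most $Ct^2\lambda^2r^d\ell^Ce^{-c\ell^d}$. Hence
\[
\E f(X')\ge\E_\nu f+\beta v/32-C\beta^2(\sqrt s\,v+1).
\]
The entropy inequality $\phi(\beta)\ge\E f(X')-I'/\beta$ and \eqref{eq:ent} now give
\[
\phi(\beta)\ge\phi(\lambda)+\beta v/64-2|\lambda|\phi'(\lambda)-1 .
\]
Together with \eqref{eq:share}, this proves \eqref{eq:ode} for small $c_1$.\hfill$\blacksquare$

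\subsection{Proof of Proposition \ref{prop:upper}}

Write $s=\psi(r)$ and $a=\max\{s,e^{-JK}r\}$. For $p'<p$ we have $\log^{p'}(2+r)=o(s)$ as $K\to\infty$, uniformly in $r$. Fix $p\ge2/\delta$ larger than the powers of the logarithm that occur below.

\medskip\noindent\textbf{(a) at $r$ implies (b) at $r$, with $A_1=CJ$.}
If $r\le(2d+8)s$, use $G_r\ge-\kappa r$. Otherwise Lemma \ref{lem:zero} gives $\pr(G_r\ge-k_0s)\ge e^{-k_0}$ with $k_0=CJK\ge2K$. Apply Proposition \ref{prop:extra} with $k=k_0u$, and with $su^{1/\delta}$ in place of $s$.

\medskip\noindent\textbf{(b) on $[1,r/2]$ implies (a) at $r$.}
We may assume $a>s$. Put $a_j=e^{-jK}a$ and $w_j=e^{-j}\sqrt{a_js}$, and let $j_*$ be the first index with $a_j\le s$. Given $x$ as in \eqref{eq:mesh}, let $x^0=0$. For $1\le j\le j_*$ choose $x^j\in a_j\bZ\times w_j\bZ^{d-1}$ with $x_1-x_1^j\in[a_j,2a_j]$ and $\|(x-x^j)_\perp\|_\infty\le w_j$. Then $|x-x^{j_*}|\le Cs$.

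For $j<j_*$ the step $x^{j+1}-x^j$ has length in $[a_j/2,Ca_j]\subset[1,r/2]$. Moreover $D(x^{j+1}-x^j)\le Ce^{-2j}s$ and $\psi(Ca_j)\le2e^{-J-j}s$. As $x$ varies, there are at most $e^{2d(j+1)K}$ pairs $(x^j,x^{j+1})$. Apply (b) to each with $u=(2d+1)(j+1)$. With probability at least $3/4$, for all $x$,
\[
\sum_{j<j_*}\tau(x^j,x^{j+1})\le\mu x_1+Cs+CA_1e^{-J}Ks .
\]
By Lemma \ref{lem:glue}, with probability at least $3/4$ we have $(j_*+1)\sup_{|y|\le Ca}\zeta(y)\le C\log^C(2+r)\le s$. Choose $J$ so large that $CA_1e^{-J}\le1/2$. Then \eqref{eq:glue} and the Lipschitz property give \eqref{eq:mesh}.

For $r\le2$ we have $a=s$, so (a) holds. Induction over dyadic ranges of $r$ completes the proof.\hfill$\blacksquare$

\section{The Growth Step}\label{sec:growth}

The goal of this section is the following result.

\begin{prop}\label{prop:growth}
For every $A\ge1$ there is $H\ge1$ such that the following holds for large $K$. Let $m\ge1$ and $s=b(m)>b_0$, and let $(a,s)$ be a mesh with $e^{-AK}m\le a\le\max\{m,s\}$. Then $b(r)>s(r/m)^{1/K}$ for some $r\in[1,e^{HK}m]$.
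\end{prop}

Throughout the section we assume, for a contradiction, that
\begin{equation}\label{eq:slow}
b(r)\le s(r/m)^{1/K}\qquad\text{for }1\le r\le e^{HK}m .
\end{equation}
Constants $c,C$ may now depend on $A$, but \emph{not on $H$}. We take $K$ large in terms of $A$ and $H$, and $o(\cdot)$ refers to $K\to\infty$. Note that $s\le\mu m$, so $a\le Cm$. Define
\[
R=e^{\sqrt K}m,\qquad n_0=e^{HK}m/10,\qquad Y=K^{p+2}s,\qquad\vartheta=2C_1\sqrt{Y/R}.
\]
Then
\begin{equation}\label{eq:small}
\vartheta=o(1),\qquad\vartheta\sqrt{Y(a+Y)}=o(s),\qquad\vartheta^2(a+Y)=o(s).
\end{equation}
With $s'=(1+2K^{-1/2})s$, we have
\begin{equation}\label{eq:sprime}
b(10R)\le s',\qquad\text{and}\qquad g/s'\ge g/s-K\quad\text{for }0\le g\le K^{4/3}s .
\end{equation}

Let $W=C_HKs$, where $C_H$ is large in terms of $A$ and $H$. Let $\cG_n$ be the event that $G_n\ge-Y$ and the conclusions of Lemma \ref{lem:straight} hold. By \eqref{eq:slow} we have $sm^{-1/K}\ge b_0$, so Proposition \ref{prop:upper} applies with $\psi(r)=b_0^{-1}K^ps(r/m)^{1/K}$. Part (b) with $u=2H$, and Lemma \ref{lem:straight} with $S=e^Hs$, give
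\begin{equation}\label{eq:good}
\pr(\cG_n^c)\le e^{-HK}\qquad\text{for }n\in[n_0/2,n_0].
\end{equation}
On $\cG_n$, points $x,y$ of the geodesic with $|y_1-x_1|\le3R$ satisfy $|(y-x)_\perp|\le\vartheta R$.

\subsection{Fast crossings of a slab}

By \eqref{eq:sprime}, a moderate gain $g$ over length $R$ has probability at most $e^{-g/s+CK}$. We first prove a matching lower bound.

\begin{lem}\label{lem:gain}
For $0\le g\le K^{4/3}s$ and $R'\in[R/2,2R]$, we have $\pr(G_{R'}\ge g)\ge e^{-g/s-CK}$.
\end{lem}

\begin{pf}
Take $r\le m$ as in \eqref{eq:attain}. By \eqref{eq:glue}, FKG and the choice of $A_0$, we have $\E e^{G_{kr}/s}\ge e^k$ for all integers $k\ge1$. So with $\eta=s/(2m)\le\mu/2$, the quantity $\E e^{(G_N-\eta N)/s}$ is unbounded in $N$. Apply Lemma \ref{lem:chain} with this $\eta$, with $S=s$ and $\rho=K^2m$, and with threshold $g'=g+C'Ks$, where $C'$ is chosen below. We conclude that $Z>1/2$.

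In the second sum of $Z$, use the bounds
\[
\min\{V_\eta,g'\}\le\tfrac12(V_\eta+g'),\qquad V_\eta(z)\le V(z)-\eta\hat z_1+4\eta a,\qquad\tfrac12D(\hat z)+\eta\hat z_1\ge\eta|\hat z| .
\]
There $\eta|\hat z|\ge K^2s/4$. By \eqref{eq:cellmgf} with $S=2s$ and \eqref{eq:sum}, that term of $Z$ is at most $\exp(g'/2s+CK-K^2/8)\le1/4$. Since $V_\eta(z)\ge g'>0$ implies $V(z)\ge g'$, we get
\[
\sum_{|\hat z|\le2\rho}\pr(V(z)\ge g')\ge\tfrac14e^{-g'/s}.
\]
By \eqref{eq:cellmgf} and \eqref{eq:sum}, the terms with $D(\hat z)>K^2s$ total at most $e^{CK-K^2/4}$. There are at most $e^{CK}$ other terms. So \eqref{eq:cell} gives some $r'\le2\rho$ with $\pr(G_{r'}\ge g'-2Ks)\ge e^{-g'/s-CK}$. Cover the remaining length $R'-r'$ using Lemma \ref{lem:zero}, and join the two routes by \eqref{eq:glue} and FKG. The total loss of gain is at most $C'Ks$ if $C'$ is large.
\end{pf}

Consider a slab $\{t<x_1<t+R\}$, and points $u,v$ on its left and right faces with $|(v-u)_\perp|\le\vartheta R$. Let $U$ be the part of the slab at distance less than $\vartheta R$ from the line $uv$. A \emph{crossing} is a route from the left face to the right face, with vertices in the slab, both of whose endpoints $x$ satisfy $|(x-u)_\perp|\le10\vartheta R$. Define two events.
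\begin{itemize}
\item $E(g)$: some route from $u$ to $v$ with vertices in $U$ has gain at least $g$, and $Q\cap U$ has points within $e^{-K}$ of $u$ and of $v$.
\item $F(g)$: no crossing has gain above $g+\Delta$, and any two crossings with gains at least $2g/3$ share a vertex.
\end{itemize}

\begin{lem}\label{lem:plant}
There is a choice $\Delta=CKs\ge4Ks$ such that, for $g\in\{20\Delta,40\Delta\}$,
\[
\pr(E(g))\ge e^{-CK}\qquad\text{and}\qquad\pr(F(g)^c\mid E(g))\le e^{-K}.
\]
\end{lem}

\begin{pf}
It suffices to show that for $0\le g\le K^{5/4}s$,
\begin{equation}\label{eq:sharp}
\pr(\text{some crossing has gain}\ge g)\le e^{-g/s+CK},\qquad\pr(E(g))\ge e^{-g/s-CK}.
\end{equation}
Indeed, BK then gives $\pr(F(g)^c)\le e^{CK-(g+\Delta)/s}+e^{2CK-4g/(3s)}$, and we take $\Delta/(Ks)$ to be a large constant.

The endpoints of crossings lie in at most $e^{CK}$ pairs of cells. If $x,y$ are such endpoints, in cells with offset $z$, then by \eqref{eq:small},
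\[
D(y-x)\le D(\hat z)+C(\vartheta\sqrt{as}+\vartheta^2a)\le D(\hat z)+s .
\]
So the gain is at most $D(\hat z)+s$ plus a translate of $V(z)$. The first bound in \eqref{eq:sharp} follows from \eqref{eq:cellmgf} and \eqref{eq:sprime}.

For the second bound, let $u',v'\in[u,v]$ be at distance $l=C'Ks$ from $u,v$, and put $g'=g+2(\kappa+\mu)l$. By Lemma \ref{lem:gain}, the geodesic from $u'$ to $v'$ has gain at least $g'$ with probability at least $e^{-g'/s-CK}$. If it also stays in $U$, moving its endpoints to $u,v$ gives the required route.

Suppose it has this gain but meets $\partial U$, first at $x$. Write $x-u'=\xi\ve+y$, where $\ve$ is the direction of $v-u$ and $y\perp\ve$. Define $\omega$ and $\Theta$ with $\ve$ in place of $\ve_1$. We claim that
\begin{equation}\label{eq:detour}
\mu\big(|\xi|+\big||v'-u'|-\xi\big|-|v'-u'|\big)+\omega(x-u')+\omega(x-v')\ge cl .
\end{equation}
If $|y|=\vartheta R$, then $\omega(x-u')\ge cY\ge l$. If $x$ is on the left face, then $|\xi+l|\le2\vartheta|y|$. In that case either $\xi\le-l/2$, and the first term suffices, or $|y|\ge l/(4\vartheta)$ and $|\xi|\le|y|$. The latter gives $\omega(x-u')\ge c\min\{|y|^2/a,|y|\}\ge cl$ by \eqref{eq:small}. The right face is symmetric, so \eqref{eq:detour} holds.

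Thus the two pieces of the geodesic disjointly witness lower bounds on $\Theta(u',x)$ and $\Theta(v',x)$ whose sum is at least $g'+cl$. Round these bounds to $s'\bZ$, and apply BK and \eqref{eq:theta} with $S=s'$ and $r=3R$. This event has probability at most $e^{CK-(g'+cl)/s}$, which is negligible compared with $e^{-g'/s-CK}$ if $C'$ is large. Finally, by FKG, requiring points near $u$ and $v$ costs a factor $e^{-CK}$.
\end{pf}

\subsection{Choosing where to place the crossings}

Let $h=\lfloor HK/3\rfloor$ and $N=9^h$, so that $4RN\le n_0/4$. Fix $n\in[n_0/2,n_0]$ and an integer $1\le i<N$. Let $P_j$ be the plane $\{x_1=(4i+j)R\}$, and $\Sigma$ the slab between $P_0$ and $P_3$.

For $u\in P_0$, consider routes from $0$ to $u$ with at least one vertex and with all vertices to the left of $P_0$. Let $L(u)$ be their least cost when the edge $e$ at $u$ is charged $(|e|+e^{-K})^\alpha$. For $v\in P_3$, define $L'(v)$ in the same way, using routes to $n\ve_1$ on the right of $P_3$. Put
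\begin{equation}\label{eq:Lambda}
\Lambda_i=\min\{L(u)+\mu|v-u|+L'(v):\ |u_\perp|\le n_0,\ |(v-u)_\perp|\le\vartheta R\}.
\end{equation}
This depends only on $Q\setminus\Sigma$. On $\cG_n$, let $x$ be the first visit of the geodesic to $P_0$ and $x'$ its last visit to $P_3$. Then $(x,x')$ is allowed in \eqref{eq:Lambda}. Since edges have length and cost at most $CY$, and $e^{-K}Y=o(s)$,
\begin{equation}\label{eq:outer}
L(x)\le(\text{clock time before }x)+s,\qquad L'(x')\le(\text{clock time after }x')+s .
\end{equation}

\begin{lem}\label{lem:choose}
There is $n\in[n_0/2,n_0]$ such that, for all $1\le i<N$,
\[
\pr(\tau(0,n\ve_1)\ge\Lambda_i-4s)\ge K^{-p-3}.
\]
\end{lem}

\begin{pf}
Let $q_j=\pr(G_{n_0-3jR}\ge2Y-js)$ for $0\le j\le j_*=\lceil3Y/s\rceil$. By \eqref{eq:good}, $q_0\le1/4$ and $q_{j_*}\ge3/4$. Choose $j$ with $q_{j+1}-q_j\ge1/(2j_*)$, and let $n=n_0-3jR$.

Delete $\Sigma$ and translate everything to its right by $-3R\ve_1$. The result $Q^\flat$ is a Poisson process. With probability at least $q_{j+1}-q_j-e^{-HK}\ge K^{-p-3}$, we have $Q^\flat\in\cG_{n-3R}$ and $G_{n-3R}(Q^\flat)\ge G_n(Q)-s$. On this event, let $x,x'$ be the first and last visits to $P_0$ of the geodesic of $Q^\flat$. By \eqref{eq:straight} and \eqref{eq:small}, $\mu|x'+3R\ve_1-x|\le3\mu R+s$. Using the pair $(x,x'+3R\ve_1)$ in \eqref{eq:Lambda} and arguing as for \eqref{eq:outer}, we get
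\[
\Lambda_i\le\mu n-G_{n-3R}(Q^\flat)+3s\le\tau(0,n\ve_1)+4s .
\]
\end{pf}

\subsection{Inserting a step}

Fix this $n$. The \emph{profile} of a configuration is the function on $\{0,\dots,N\}$ given by
\[
\Phi(k)=4\mu kR-\big(\text{clock time at which the geodesic from $0$ to $n\ve_1$ first hits }\{x_1=4kR\}\big).
\]
On $\cG_n$, \eqref{eq:straight} and $G_n\ge-Y$ give
\begin{equation}\label{eq:profile}
\Phi(k)-\Phi(j)\le W\quad\text{for }j\le k,\qquad\Phi(N)-\Phi(0)\ge-2Y .
\end{equation}

\begin{lem}\label{lem:step}
Let $H$ be large and $1\le i<N$. There is a coupling of two point processes $Q',Q''$, each with density at most $e^{CK}$ with respect to $\pr$, such that the following has probability at least $e^{-K}$. Both $Q'$ and $Q''$ belong to $\cG_n$, and the difference $\Phi''-\Phi'$ of their profiles vanishes on $\{0,\dots,i\}$ and equals a constant at least $\Delta$ on $\{i+1,\dots,N\}$.
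\end{lem}

\begin{pf}
Sample $Q$, and choose a minimizing pair $(u^0,u^3)$ in \eqref{eq:Lambda} as a function of $Q\setminus\Sigma$. Let $u^j$ be the point of $[u^0,u^3]$ on $P_j$. For $j=1,2,3$, define $U_j$, $E_j$ and $F_j$ as above, for the slab between $P_{j-1}$ and $P_j$ and the points $u^{j-1},u^j$.

Obtain $Q'$ by resampling each $U_j$ conditionally on $E_j(20\Delta)$. Obtain $Q''$ from $Q'$ by resampling $U_2$ conditionally on $E_2(40\Delta)$. In either configuration, write $g_j$ for the gain imposed in $U_j$. Given $Q\setminus\Sigma$, each configuration is Poisson in $\Sigma$, conditioned on the increasing event $\bigcap_jE_j(g_j)$. So Lemma \ref{lem:plant} gives the density bound.

We require the event of Lemma \ref{lem:choose} for $Q$. For both $Q'$ and $Q''$ we require $\cG_n$, the events $F_j(g_j)$, and $\zeta_\Sigma(u^j)\le Ks$ for all $j$. These last three requirements fail with probabilities at most $2e^{CK-HK}$, $6e^{-K}$ and, by FKG, $Ce^{-K^c}$. So all requirements hold with probability at least $K^{-p-3}/2\ge e^{-K}$. Assume that they do, and consider either of $Q'$ and $Q''$.

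Join the routes attaining $L(u^0)$ and $L'(u^3)$ to the Poisson points of $\Sigma$ nearest to $u^0$ and $u^3$, which are within $e^{-K}$ of them. Then connect the three imposed routes by Lemma \ref{lem:glue}. This gives
\begin{equation}\label{eq:up}
\tau(0,n\ve_1)\le\Lambda_i-(g_1+g_2+g_3)+3Ks .
\end{equation}
No route in $Q$ is this cheap, so the geodesic has a vertex in $U_1\cup U_2\cup U_3$.

For $j=1,2$, let $\pi_j$ be the piece of the geodesic that ends at its first visit to $P_j$ and starts at the preceding visit to $P_{j-1}$. Let $\pi_3$ start at its last visit to $P_2$ and end at the next visit to $P_3$. By \eqref{eq:straight}, and because of the vertex just found, $\pi_j$ is a crossing of the $j$-th slab.

Let $x,x'$ be as in \eqref{eq:outer}. The vector $x'-x$ is the sum of the displacements of the $\pi_j$ and of four vectors orthogonal to $\ve_1$, each of length at most $C_1\sqrt{Y(a+Y)}$. Project onto the direction of $x'-x$, whose slope is at most $\vartheta$. By \eqref{eq:small} the four vectors contribute $o(s)$. Hence, by \eqref{eq:outer},
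\begin{equation}\label{eq:down}
\tau(0,n\ve_1)\ge\Lambda_i-\sum_{j=1}^3\operatorname{gain}(\pi_j)-3s .
\end{equation}
By $F_j(g_j)$ we have $\operatorname{gain}(\pi_j)\le g_j+\Delta$ for each $j$. Comparing \eqref{eq:up} with \eqref{eq:down} then shows that $\operatorname{gain}(\pi_j)\ge g_j-3\Delta\ge2g_j/3$. The same two inequalities show that $\tau(0,n\ve_1)$ is smaller in $Q''$ than in $Q'$ by at least $16\Delta$.

The configurations $Q'$ and $Q''$ agree outside the middle slab. By $F_1$ and $F_3$, their pieces $\pi_1$ share a vertex $q$, and their pieces $\pi_3$ share a vertex $\bar q$. Before $q$, both geodesics stay to the left of $P_1$, so their initial parts can be exchanged. By optimality these parts have equal cost, and by the lexicographic rule they coincide. In the same way the geodesics coincide after $\bar q$. Their first visit to $P_0$ precedes $q$. By \eqref{eq:straight}, their first visit to $P_4$ comes after $\bar q$. So $\Phi''-\Phi'$ is zero up to $i$, and from $i+1$ on it equals the difference of the two passage times.
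\end{pf}

\subsection{Steps are rare}

Consider the intervals $[k3^j,(k+1)3^j]\subset[0,N]$ with $k\in\bZ$ and $1\le j\le h$. Call one \emph{unbalanced} for $\Phi$ if the maxima of $\Phi$ over its closed first and last thirds differ by at least $\Delta/2$. Call $i\in\{0,\dots,N-1\}$ \emph{marked} if $[i,i+1]$ lies in at least $h/8$ unbalanced intervals.

\begin{lem}\label{lem:tree}
If $\Phi$ satisfies \eqref{eq:profile}, then the fraction of marked indices is at most
\[
2^{4W/\Delta}(5/6)^{h/8}+3^{1-h}\,Y/W .
\]
\end{lem}

\begin{pf}
There are $3^h$ intervals of length $3^h$. Suppose $\Phi$ oscillates by more than $2W$ on $k$ of them. On each of these it must fall by more than $2W$, and before, between and after these falls it rises by at most $W$. So $-2Y\le-2kW+(k+1)W$, which gives $k\le3Y/W$.

Start from any other interval $I_0$ of length $3^h$, and let $I_{j+1}$ be a uniformly chosen third of $I_j$. If $I_j$ is unbalanced, then with probability at least $1/3$ the maximum of $\Phi$ drops by at least $\Delta/2$ at this step. So if $\nu_j$ counts the unbalanced intervals among $I_0,\dots,I_{j-1}$, then
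\[
(6/5)^{\nu_j}\,4^{(\max_{I_j}\Phi-\max_{I_0}\Phi)/\Delta}
\]
is a supermartingale. The total drop is at most $2W$, so $\E(6/5)^{\nu_h}\le2^{4W/\Delta}$. Apply Markov's inequality.
\end{pf}

\begin{pf}[Proof of Proposition \ref{prop:growth}]
Suppose at least $h/4$ of the last $h$ ternary digits of $i$ equal $1$. By the law of large numbers, at least half of the indices have this property. Then $[i,i+1]$ lies in the middle third of at least $h/4$ intervals. On the event of Lemma \ref{lem:step}, each of these is unbalanced for $\Phi'$ or for $\Phi''$. So $i$ is marked for one of the two profiles, and the density bound gives
\[
\pr(\cG_n\text{ holds and }i\text{ is marked})\ge e^{-CK}.
\]
Average over $i$. Since $W/\Delta\le C_H$ and $Y/W\le K^{p+1}$, Lemma \ref{lem:tree} gives $e^{-CK}\le e^{-cHK}$ for large $K$. Neither $c$ nor $C$ depends on $H$, so this is false for large $H$.
\end{pf}

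\section{The Induction}\label{sec:induction}

\subsection{The initial step}

Let $B(K)=\sup_{r\ge1}b(r)r^{-1/K}\in[b_0,\infty]$.

\begin{lem}\label{lem:initial}
There are arbitrarily large $K$ with $B(K)>K^p$.
\end{lem}

\begin{pf}
Otherwise there are arbitrarily large $K$ with $B(2K)\le2^{p+1}B(K)<\infty$. For such $K$, the supremum $B(K)$ is attained at some $m$. Then $B(K)m^{1/(2K)}\le B(2K)$, so $m\le4^{(p+1)K}$. Also $s=b(m)\ge B(K)>b_0$ for large $K$, because $b$ eventually exceeds $b_0$. Proposition \ref{prop:growth}, with the mesh $(s,s)$ and $A=2(p+1)$, contradicts the maximality of $m$.
\end{pf}

\subsection{The induction step}

Let $H$ be given by Proposition \ref{prop:growth} for $A=J$, and fix a large $K$ with $B(K)>K^p$. From now on constants may depend on $H$ and $K$, which depend only on $d$ and $\alpha$.

\begin{lem}\label{lem:power}
For all large $n$,
\begin{equation}\label{eq:power}
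b(r)\le e^H(r/n)^{1/K}b(n)\qquad\text{for }1\le r\le n .
\end{equation}
Moreover $(e^{-JK}n,e^Hb(n))$ is a mesh, and
\begin{equation}\label{eq:tails}
\pr(|G_n|\ge tb(n))\le Ce^{-t^c}\qquad\text{for all }t\ge0.
\end{equation}
\end{lem}

\begin{pf}
Let $B$ be the maximum of $b(r)r^{-1/K}$ on $[1,n]$, attained at $m$. For large $n$ we have $B\ge K^p$. Proposition \ref{prop:upper}(a) supplies the mesh needed in Proposition \ref{prop:growth}, so the value $B$ is exceeded at some $r\le e^{HK}m$. Hence $m>e^{-HK}n$, and $B\le b(n)m^{-1/K}\le e^Hb(n)n^{-1/K}$. This is \eqref{eq:power}. The other claims follow from \eqref{eq:b}, from $b(n)=o(n)$, and from Proposition \ref{prop:upper} with $\psi$ equal to the right side of \eqref{eq:power}.
\end{pf}

\begin{lem}\label{lem:lower}
For all large $n$, we have $b(2n)\le Cb(n)$ and $\pr(G_n\ge cb(n))\ge c$.
\end{lem}

\begin{pf}
Let $m$ be large, and use the mesh $(a,s)=(e^{-JK}m,e^Hb(m))$. Apply Lemma \ref{lem:chain} with $S=s$, $\rho=m/2$, $g=\infty$ and $\eta=\gamma s/m$, where $\gamma$ is a large constant. For large $m$ we have $\eta\le\mu/2$. As in Lemma \ref{lem:gain},
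\[
\E e^{V_\eta(z)/s}\le C\exp\big(-D(\hat z)/(2s)-\gamma(|\hat z|-4a)/m\big).
\]
So $Z\le Ce^{-\gamma/4}\le1/2$ and $Z_0\le Ce^\gamma$. Take $m=n/L$. For each fixed $L\ge1$ and all large $n$, we obtain
\begin{equation}\label{eq:moment}
\E\exp\Big(\frac{G_r}{e^Hb(n/L)}\Big)\le C_L\qquad\text{for all }r\le n .
\end{equation}
With $L=2$, Jensen's inequality gives $b(n)\le Cb(n/2)$.

By \eqref{eq:power} we can also choose $L$ so that $e^Hb(n/L)\le b(n)/2$. Take $r$ as in \eqref{eq:attain}. Then $\E e^{G_r/b(r)}\ge e$ and $\E e^{2G_r/b(r)}\le C$, so $\pr(G_r\ge b(r)/2)\ge c$ by the Paley--Zygmund inequality. Since $b(r)=b(n)$, \eqref{eq:power} gives $r\ge cn$.

Apply this conclusion to $n/L'$, for a large constant $L'$, to get such an $r\in[cn/L',n/L']$. Write $n=kr+r'$ with $k$ an integer and $r'\in[r,2r]$, so that $L'-2\le k\le L'/c$. Each of the events $\{G_{r'}\ge-Cb(r)\}$ and $\{\zeta(0)\le b(r)/4\}$ has probability at least $1/2$. By \eqref{eq:glue} and FKG, $\pr(G_n\ge(k/4-C)b(r))\ge c_{L'}$. Fix $L'$ with $k/4-C\ge1$. Finally, $b(r)\ge cb(n)$ by the first claim.
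\end{pf}

\subsection{Proofs of the main results}

\begin{pf}[Proof of Theorems \ref{thm:growth} and \ref{thm:conc}]
By \eqref{eq:glue}, $|T_n-\mu n+G_n|\le\zeta(0)+\zeta(n\ve_1)$, and $b(n)\to\infty$ by \eqref{eq:power}. So \eqref{eq:tails} and Lemma \ref{lem:lower} give Theorem \ref{thm:conc} with $b(n)$ in place of $\sigma_n$. Its first part gives $\sigma_n\le Cb(n)$. Its second part and $\E T_n\ge\mu n$ give $\sigma_n\ge cb(n)$. Theorem \ref{thm:conc} follows, and \eqref{eq:power} gives Theorem \ref{thm:growth} with $\theta=1/K$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:wander}]
Adding the endpoints $0$ and $n\ve_1$ to $M(0,n\ve_1)$ gives a route of cost at most $T_n+\zeta(0)+\zeta(n\ve_1)$. For $C\le t\le c\sqrt{n/\sigma_n}$, apply Lemma \ref{lem:straight} with the mesh of Lemma \ref{lem:power}, with $S=Cb(n)$, and with $W=Y=c't^2b(n)$ for a small $c'$. By Theorem \ref{thm:conc} the route costs at most $\mu n+Y$ outside an event of probability $Ce^{-t^c}$, so \eqref{eq:straight} gives the claim. By monotonicity in $t$, it extends to $t\le C\sqrt{n/\sigma_n}$ after changing the constants. For larger $t$, use \eqref{eq:linear} with $r=t\sqrt{n\sigma_n}$, noting that the route costs at most $\kappa n+2\zeta(0)+2\zeta(n\ve_1)$.
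\end{pf}

The same proof applies to the geodesic for $\tau$.

\medskip
\begin{pf}[Proof of Theorem \ref{thm:mean}]
The upper bound follows from Theorem \ref{thm:conc}. For the lower bound, fix a large integer $k$, let $n$ be large, and put $s=b(n)$ and $w=k^{1/8}\sqrt{ns}$. Let $\tau^*$ be the least cost of a route from $0$ to $n\ve_1$ with vertices in the tube $\{-n/2<x_1<3n/2,\ |x_\perp|<w\}$, and let $X=\min\{\tau^*-\mu n,ks\}$. By the wandering bound and \eqref{eq:tails}, $X=-G_n$ outside an event of probability $Ce^{-k^c}$. Also $|X|\le|G_n|+ks$. Hence $\|X+G_n\|_4\le s/k$, and so $\var X\ge cs^2$ and $\|X\|_4\le Cs$.

Let $\Xi^\pm$ be the sum of the translates of $X$ by $jn\ve_1\pm w\ve_2$, for $1\le j\le k$. The two sums are independent and identically distributed. In each, the terms are $1$-dependent and, by FKG, positively correlated. So $\Xi^+-\Xi^-$ has second moment at least $cks^2$ and fourth moment at most $Ck^2s^4$. By H\"older's inequality, $\E|\Xi^+-\Xi^-|\ge c\sqrt k\,s$.

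Travel from $0$ to $(k+2)n\ve_1$ along the row of tubes with the smaller sum. The first and last legs have length at most $n+k^{1/4}s$. By \eqref{eq:glue} and \eqref{eq:tails},
\begin{align*}
0\le\E T_{(k+2)n}-\mu(k+2)n&\le\E\min\{\Xi^+,\Xi^-\}+Ck^{1/4}s+Ck\\
&\le k(\E T_n-\mu n)-c\sqrt k\,s+Ck^{1/4}s+Ck .
\end{align*}
The constants do not depend on $k$. For $k$ large and then $n$ large, this gives $\E T_n-\mu n\ge cs/\sqrt k$. Since $s\ge c\sigma_n$, the proof is complete.
\end{pf}

\end{document}
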